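# Smooth rigidity for pairs of nonlinear Anosov diffeomorphisms near irreducible toral automorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L$ be a generic hyperbolic automorphism of $\mathbb T^d$, with $d$ arbitrary. We prove that any two $C^\infty$ diffeomorphisms that are $C^1$-close to $L$ and have the same periodic data are $C^\infty$ conjugate. Neither is assumed to be linear. This removes the transitivity hypothesis from Gogolev's 2008 theorem and proves his higher regularity conjecture in the smooth category, which was open even on $\mathbb T^3$. Near every irreducible hyperbolic automorphism, we show that a $C^{1+\alpha}$ conjugacy between smooth maps is smooth. Finally, we show that Gogolev's global conjecture on $\mathbb T^3$ fails in $C^r$ for every $1<r<2$.

## 1. Introduction

Let $f,g$ be Anosov diffeomorphisms of $\mathbb T^d$ and let $h$ be a homeomorphism with $hf=gh$. They have the *same periodic data* if $Df^n(x)$ and $Dg^n(hx)$ are conjugate whenever $f^nx=x$. The basic question is whether this forces $h$ to be smooth.

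It does for $d=2$, by work of de la Llave, Marco and Moriyón; see [dlL]. It fails near every automorphism whose characteristic polynomial is reducible over $\mathbb Q$ ([dlL], [G1, Theorem B]). The other automorphisms are called *irreducible*.

### Previous results

When **one of the two maps is linear**, the irreducible case is well understood. Regularity $C^{1+\text{Hölder}}$ was obtained locally in [G1, GKS1], and globally by DeWitt–Gogolev [DG], Kalinin–Sadovskaya [KS2] and Wang [W]. It was improved to $C^\infty$ by Gogolev [G2] on $\mathbb T^3$, and by Kalinin–Sadovskaya–Wang [KSW] in all dimensions.

These results describe a single smooth conjugacy class. A classification requires comparing **two nonlinear maps**, and here much less was known.

* Gogolev–Guysinsky [GG] obtained a $C^{1+\text{Hölder}}$ conjugacy near automorphisms of $\mathbb T^3$ with real spectrum.
* Gogolev [G1, Theorem A] extended this to irreducible automorphisms of $\mathbb T^d$ with real eigenvalues of distinct moduli. He assumed that the intermediate foliations of $f$ are transitive ("Property $\mathcal A$"). He expected this assumption to be unnecessary, and conjectured that $h$ is almost as smooth as $f$ and $g$ [G1, Conjecture 2].
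* Gogolev–Rodriguez Hertz [GRH1] proved smoothness for a class of "very non-algebraic" codimension one diffeomorphisms. Marshall Reber–Pavez-Molina [MP] completed the local problem on $\mathbb T^3$ with non-real spectrum. See also [GL] for perturbations of de la Llave's examples and [GRH2] for the symplectic setting.

Higher regularity for real spectrum on $\mathbb T^3$ is [GRH1, Problem 1.6], and is recorded as open in [MP].

### New results

Call $r\in(1,\infty]$ *resonant* for $L$ if $r=\log|\lambda|/\log|\mu|$ for two eigenvalues $\lambda,\mu$ of $L$. There are finitely many resonant values, and $\infty$ is not one of them. We write $C^{r-}$ for "$C^\sigma$ for every $\sigma<r$", so that $C^{\infty-}=C^\infty$.

**Theorem A.** *Let $L$ be an irreducible hyperbolic automorphism of $\mathbb T^d$ such that*

$$\text{distinct eigenvalues of equal modulus are complex conjugate.}\tag{G}$$

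*Let $r\in(1,\infty]$ be nonresonant. There is a $C^1$-neighborhood $\mathcal U$ of $L$ in $\mathrm{Diff}^r(\mathbb T^d)$ with the following property. If $f,g\in\mathcal U$ have the same periodic data under the conjugacy $h$ close to the identity, then $h$ is a $C^{r-}$ diffeomorphism.*

Only the equality of periodic eigenvalues is used. The hypotheses on $L$ hold for a set of density one in $SL(d,\mathbb Z)$ [GKS2]. Thus, near a generic automorphism, the periodic eigenvalues determine the $C^\infty$ conjugacy class.

The passage to higher regularity does not need (G).

**Theorem B.** *Let $L$ be any irreducible hyperbolic automorphism, let $r\in(1,\infty]$ be nonresonant, and let $\alpha>0$. There is a $C^1$-neighborhood $\mathcal U$ of $L$ in $\mathrm{Diff}^r(\mathbb T^d)$ such that every $C^{1+\alpha}$ conjugacy between two elements of $\mathcal U$ is $C^{r-}$.*

For resonant $r$, apply these theorems with a slightly smaller exponent. They give $C^{r-\delta}$ for each $\delta>0$, on a neighborhood that depends on $\delta$.

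Gogolev also conjectured that, for all $C^r$ Anosov diffeomorphisms of $\mathbb T^3$ with $r>1$, equal periodic data force $h$ to be $C^1$ [G1, Conjecture 1]. As stated, this is false.

**Theorem C.** *For each $1<r<2$ there are a $C^\infty$ Anosov diffeomorphism $f$ of $\mathbb T^3$ and diffeomorphisms $g$, arbitrarily $C^r$-close to $f$, with the same periodic data as $f$, such that the conjugacy close to the identity is not Lipschitz.*

The global conjecture for $r\ge2$, and Theorem A without (G), are not settled here.

### Method

Each obstruction to regularity turns out to be invariant along a subfoliation $F$ of the unstable foliation. The leaves of $F$ are not known to be dense, and we do not prove Property $\mathcal A$. We show instead that bounded chains of $F$-paths and stable paths fill a ball in a *linear* invariant subspace (Lemma 3.1). Under iteration this ball becomes dense, while the stable legs of the chains disappear.

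This gives two vanishing statements, Propositions 3.3 and 3.4. The first replaces Property $\mathcal A$, and the second gives higher regularity. Pairs of complex eigenvalues need a further idea: along the corresponding leaves, the conjugacy produces an entire weak solution of a Monge–Ampère equation.

## 2. Preliminaries

Write $\mathbb R^d=\bigoplus E_i$, where $E_i$ corresponds to the eigenvalues of modulus $\rho_i$, and $\rho_i$ increases with $i$. The unstable indices are $1,\dots,k$, and the stable indices are $\le0$. Since $L$ is diagonalizable over $\mathbb C$, we may choose a Euclidean norm in which the $E_i$ are orthogonal and $\rho_i^{-1}L|_{E_i}$ is an isometry. The projections are denoted $\pi_i,\pi_{\ge j},\pi_{>j}$. Lifts to $\mathbb R^d$ keep their names.

**Convention on constants.** The size of $\mathcal U$ is governed by a small parameter $\varepsilon$. *All Hölder exponents, and the constants written $\beta>0$, $\theta<1$, $K$, are independent of $\varepsilon,f,g$.* They may change from line to line. We choose $\varepsilon$ last, subject to finitely many conditions. Constants implicit in $\lesssim$ may depend on $f,g$, but not on points, scales or times.

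The following facts about $f\in\mathcal U$ are standard; see [HPS], [G1, §6.1] and [GKS1].

**(F1)** There is a bi-Hölder homeomorphism $H=H_f$ with $Hf=LH$ and $H-\mathrm{id}$ periodic. Put $p=H^{-1}(0)$, a fixed point of $f$.

**(F2)** There is a Hölder invariant splitting $\bigoplus E_i^f$. Let $\Pi_i(x):\mathbb R^d\to E_i$ be the projection onto $E_i^f(x)$ along the other summands, followed by $\pi_i$. Then $\Pi_i(fx)Df(x)=A_i(x)\Pi_i(x)$, where $A_i$ is close to $L|_{E_i}$ and $\|A_i^{\pm1}\|\le\rho_i^{\pm1}e^\varepsilon$.

**(F3)** For $1\le j\le k$, the bundle $E^f_{\ge j}$ is tangent to a foliation $W_{\ge j}$. Its leaves are uniformly $C^r$ graphs of small slope over $E_{\ge j}$. Bounded pieces of leaves depend Hölder continuously on the base point. The bundle $E_1^f\oplus\dots\oplus E_j^f$ is tangent to a foliation $W_{\le j}$, which $H$ maps to the corresponding linear foliation. Put $W_j=W_{\le j}\cap W_{\ge j}$ and $W_{>j}=W_{\ge j+1}$. The leaves of $W_{>k}$ are points.

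If $y,y'$ lie on one leaf of $W_{\ge j}$, then for all $n\ge0$,
$$(\rho_je^{-\varepsilon})^n|y-y'|\lesssim|\pi_{\ge j}(f^ny-f^ny')|\lesssim1+\rho_k^n|\pi_{\ge j}(Hy-Hy')|.$$
So $y\mapsto\pi_{\ge j}(Hy-Hx)$ is injective on $W_{\ge j}(x)$, with locally Hölder inverse. It is onto $E_{\ge j}$, being at bounded distance from the graph projection. Denote its inverse by $Y_x$. By (F3), $Y_x(w)$ is jointly Hölder for bounded $w$. The sets $Y_x(w+E_j)$ are the leaves of $W_j$ in $W_{\ge j}(x)$.

We also use an elementary interpolation principle.

**(I)** If Hölder maps $u_n$ have Hölder norms $\lesssim K^n$ and $\sup|u_{n+1}-u_n|\lesssim\theta^n$, then their limit is Hölder.

A Hölder matrix cocycle $B$ over $f$ is *pinched at rate $\rho$* if $\|B^{\pm1}\|\le\rho^{\pm1}e^\varepsilon$. Write $B^n(x)=B(f^{n-1}x)\cdots B(x)$. Such a cocycle has holonomies [KS1]
$$U^B_{xy}=\lim B^n(f^{-n}y)B^n(f^{-n}x)^{-1},\qquad S^B_{xy}=\lim B^n(y)^{-1}B^n(x),$$
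defined for $y\in W^u(x)$ and $y\in W^s(x)$ respectively. They compose along leaves and satisfy $U^B_{fx,fy}B(x)=B(y)U^B_{xy}$, and likewise for $S^B$. At bounded distances they differ from the identity by $O(|x-y|^\beta)$.

These formulas show that a Hölder conjugacy between pinched cocycles intertwines their holonomies. Likewise, an invariant line field that is Hölder near a periodic orbit is preserved by the holonomies along the stable and unstable leaves of that orbit.

The next lemma is a quotient form of nonstationary linearization; compare [GK].

**Lemma 2.1.** *Fix $j\ge1$ and put $A=A_j$. There are locally uniformly $C^r$ submersions $s_x:W_{\ge j}(x)\to E_j$ such that $s_x(x)=0$, $Ds_x(x)=\Pi_j(x)$, and*
$$s_{fx}(fy)=A(x)s_x(y),\qquad s_x(z)=s_x(y)+U^A_{yx}s_y(z).\tag{2.1}$$
*The value $s_x(y)$ is jointly Hölder for bounded $|x-y|$. The fibers of $s_x$ are the leaves of $W_{>j}$, and $s_x:W_j(x)\to E_j$ is a $C^{1+\beta}$ diffeomorphism.*

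*Proof.* Put $x_n=f^{-n}x$, $y_n=f^{-n}y$, and
$$s_x(y)=\lim A^n(x_n)\Pi_j(x_n)(y_n-x_n).$$
Consecutive terms differ by $A^n(x_n)\Pi_j(x_n)$ applied to the first order Taylor remainder of $f$ at $x_{n+1}$. On bounded pieces of leaves, each finite $C^\ell$ norm of $y\mapsto y_n-x_n$, with $\ell\le r$, is $\lesssim(\rho_je^{-\varepsilon})^{-n}$. So the differences have $C^\ell$ norm
$$\lesssim(\rho_je^\varepsilon)^n(\rho_je^{-\varepsilon})^{-n\min(r,2)}\le\theta^n.$$
This gives convergence, and (I) gives the Hölder dependence.

Differentiating the limit gives $Ds_x(y)=U^A_{yx}\Pi_j(y)$. This implies the second identity in (2.1), and the first is immediate. The last two assertions hold in a uniform neighborhood of $x$ by the implicit function theorem. They hold globally by (2.1) and backward iteration. ∎

Call a point *transitive* if its forward orbit is dense. The use of such points below follows [GG, G1].

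**Lemma 2.2.** *Some leaf of $W_j$ consists of transitive points, up to a set of zero leaf volume.*

*Proof.* On a leaf of $W_{\le j}$, use the quasi-metric $\max_{1\le i\le j}|\pi_i(Hx-Hy)|^{1/\log\rho_i}$. The map $f$ multiplies it by $e$. By bounded distortion, leaf volume is doubling for this quasi-metric.

Let $O\subset\mathbb T^d$ be nonempty and open. The foliation $W_{\le j}$ is minimal, by irreducibility and (F3). So every ball of some fixed large radius has a definite proportion of its volume in $O$. By bounded distortion, a definite proportion of every small ball eventually visits $O$. The set of points that never visit $O$ therefore has no density points, and is null. Hence almost every point of the leaf is transitive.

Now apply Fubini's theorem successively to the submersions of Lemma 2.1 with indices $1,\dots,j-1$. ∎

We call such a leaf *good*.

## 3. Accessibility and two vanishing statements

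Let $F$ be one of the foliations $W_j$ or $W_{\ge j}$, with $1\le j\le k$. A *chain* is a finite concatenation of paths, called legs, each lying in a leaf of $F$ or of $W^s$. Set
$$V=\operatorname{span}\{Hy-Hx:\ x\in\mathbb R^d,\ y\in F(x)\}\subset E^u.$$
This is a nonzero $L$-invariant subspace.

Let $K_M$ be the set of $z\in V$ such that $H^{-1}z$ is joined to $p$ in $\mathbb R^d$ by a chain with at most $M$ legs, each of length at most $M$. The set $K_M$ is compact.

**Lemma 3.1.** *Some $K_M$ has nonempty interior in $V$.*

This is a nonlinear relative of Yamabe's theorem on arcwise connected subgroups. The proof uses a general position argument of a kind familiar in geometric topology.

*Proof.* Transport the foliations by $H$. For $z,z'\in V$, write $z\sim z'$ if they are joined by a chain. The class of $0$ is $O=\bigcup_MK_M$.

*Step 1. Let $D\subset V$ be an open ball, $z\in D$, and $D'\subset D$ a nonempty open set. There are a neighborhood $N$ of $z$ and a homotopy $G_t:N\to D$, starting at the inclusion, with $G_1(N)\subset D'$ and $G_t(z')\sim z'$ for all $z'$ and $t$.*

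Let $\gamma$ be an $F$-path starting at a point $a$. Using foliation charts, extend it to a continuous family of $F$-paths $\gamma_{a'}$ starting at the points $a'$ near $a$. The subgroup $E^s+\mathbb Z^d$ is dense in $\mathbb R^d$. So for any $z_0\in V$ there is an element $e$ of it with $z_0+e$ as close to $a$ as we wish. The formula
$$z'\mapsto z'+\gamma_{z'+e}(t)-\gamma_{z'+e}(0)$$
defines a homotopy in $V$ near $z_0$. It preserves classes, because it is realized by a stable leg, an $F$-leg and another stable leg. It moves $z_0$ along a path arbitrarily close to the translate of $\gamma$.

For every $\delta>0$, the displacements of $F$-paths of diameter less than $\delta$ span $V$. Choose a basis among them. Steps by these vectors and their negatives can follow any segment to within $O(\delta)$. Follow a segment from $z$ into $D'$ in this way, and compose the corresponding finitely many local homotopies. This proves Step 1.

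*Step 2.* Suppose that every $K_M$ is nowhere dense. We prove the following statement by induction on $a$.

$(P_a)$: For every $M$, every continuous map from a compact polyhedron of dimension $\le a$ to $V$ is a uniform limit of maps that avoid $K_M$.

The statement $(P_0)$ is clear. Assume $(P_a)$. By Baire's theorem, such maps can even be approximated by maps that avoid $O$.

Fix $M$, a point $z$ and a ball $D\ni z$. Choose a ball $D'\subset D\setminus K_M$, and take an open $N$ and $G_t$ from Step 1. Let $i\le a$. Any map $S^i\to N\setminus K_M$ is homotopic in $N\setminus K_M$ to a map that avoids $O$. Since $G_t$ preserves classes, it then carries this map into $D'$ without meeting $O$. Hence the original map extends to a map of the $(i+1)$-ball into $D\setminus K_M$.

By compactness, the following therefore holds uniformly on bounded sets: sufficiently small $i$-spheres in $V\setminus K_M$, with $i\le a$, bound small singular balls in $V\setminus K_M$. Given a map of an $(a+1)$-dimensional polyhedron, triangulate finely, move the images of the vertices off $K_M$, and fill in the simplices in order of dimension. This proves $(P_{a+1})$.

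For $a=\dim V$, we find that the inclusion of the unit ball is a uniform limit of maps omitting $0\in K_M$. This contradicts Brouwer's theorem. ∎

**Lemma 3.2.** *There is $M$ such that for every $y\in\mathbb T^d$ and $n\ge0$ there is a chain from $p$, with at most $M$ legs, having the following properties.*

1. *Its stable legs have length $\lesssim\theta^n$, and it ends at distance $\lesssim\theta^n$ from $y$.*
2. *For each pinched cocycle, the product of the holonomies along any consecutive legs, and its inverse, have norm $\lesssim e^{2\varepsilon n}$.*

*Proof.* The complexification of $V$ contains an eigenvector $v$ whose entries are algebraic integers in a field of degree $d$. For $m\in\mathbb Z^d\setminus0$, irreducibility gives $m\cdot v\ne0$. Taking the field norm gives $|m\cdot v|\gtrsim|m|^{1-d}$.

Take a standard bump function on $\mathbb T^d$ of radius $\delta$ and integral one. Average it, with a smooth weight, over a ball of radius $R$ in $V$. By Fourier expansion the result is $1+O(R^{-1}\delta^{-2d})$. So such a ball is $O(R^{-1/2d})$-dense in $\mathbb T^d$.

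By Lemma 3.1, $L^nK_M$ contains a ball of $V$ of radius $\gtrsim\rho_1^n$. Thus we may take the image under $f^n$ of a chain with at most $M$ legs of length at most $M$. This gives (1). By equivariance, each product in (2) has the form $B^n(x')QB^n(x)^{-1}$ with $Q^{\pm1}$ bounded. This gives (2). ∎

**Proposition 3.3.** *Let $B$ be pinched, and let $\xi$ be a Hölder vector function on $\mathbb T^d$ with $\xi(y)=U^B_{xy}\xi(x)$ whenever $y\in F(x)$. If $\xi(p)=0$, then $\xi=0$.*

*Proof.* Follow the chain of Lemma 3.2. Holonomy transports $\xi$ exactly along the $F$-legs, and with error $\lesssim\theta^n$ along the stable legs. So $|\xi(y)|\lesssim e^{2\varepsilon n}\theta^n\to0$. ∎

For the second statement, fix an integer $N$. Write $u\equiv u'$ if $u-u'$ is a polynomial of degree at most $N$, and put
$$[u]_R=\inf_{\deg P\le N}\ \sup_{|v|\le R}|u(v)-P(v)|.$$

**Proposition 3.4.** *Let $1\le j<k$ and $A=A_j$. Let $B$ be a cocycle on a Euclidean space $E'$, pinched at rate $\rho_j^\kappa$, where $0<\kappa\le N$. Let $\Psi_x:E_j\to E'$, $x\in\mathbb T^d$, be continuous maps, jointly Hölder in $(x,v)$ for $|v|\le2$. Suppose that*
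$$\Psi_{fx}\circ A(x)\equiv B(x)\Psi_x,\tag{3.1}$$
$$\Psi_y\circ U^A_{xy}\equiv U^B_{xy}\Psi_x(s_x(y)+\cdot)\qquad\text{for }y\in W_{\ge j}(x).\tag{3.2}$$
*Then $\Psi_x\equiv0$ for every $x$.*

*Proof.* Write $\Psi=\Psi_p$, $A_p=A(p)$, $B_p=B(p)$ and $m=\dim E_j$.

*Step 1: approximate homogeneity.* Apply Lemma 3.2 with $F=W_{>j}$. Along an $F$-leg we have $s_x(y)=0$, so by (3.2) the holonomies transport $\Psi_x$ exactly, modulo polynomials. Along a stable leg they do so with error $\lesssim\theta^n$ in $[\cdot]_1$. Thus for every $y$ and all large $n$ there are linear maps $a,b$ with
$$\|a^{\pm1}\|,\|b^{\pm1}\|\le\Lambda_n,\qquad[\Psi_y-b\Psi\circ a]_{1/\Lambda_n}\lesssim\Lambda_n\theta^n,\qquad\Lambda_n=Ce^{2\varepsilon n}.\tag{3.3}$$

*Step 2: a pigeonhole argument.* Let $\Gamma=\{w:\Psi(w+\cdot)\equiv\Psi\}$. This is a closed subgroup of $E_j$, and $A_p\Gamma=\Gamma$ by (3.1). Since $A_p^{-1}$ contracts, $\Gamma$ is a linear subspace. Suppose that $\Gamma\ne E_j$.

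Define $q$ by $q^{2\kappa+1}=\theta^n$, and write $X\preceq Y$ for $X\lesssim q^{-K\varepsilon}Y$. Consider a cubical grid of spacing $q^2$ in the ball $|w|\le q$ of $E_j$. It has about $q^{-m}$ points. Apply (3.2) and (3.3) to the point $y\in W_j(p)$ with $s_p(y)=w$. We obtain $a_w,b_w$, with norms and inverse norms $\preceq1$, such that
$$[\Psi(w+\cdot)-b_w\Psi\circ a_w]_{q^{1/2}}\preceq q^{2\kappa+1}.$$

Let $\nu$ be the dimension of the space of pairs of matrices $(a,b)$. Our pairs occupy $\preceq q^{-1/2}$ cells of diameter $q^{1/2\nu}$. So one cell receives $\succeq q^{1/2-m}$ grid points. Fix one such point $w$. Only $O(q^{1-m})$ grid points lie within $q^2$ of the proper affine subspace $w+a_w^{-1}\Gamma$. Hence some $w'$ with its pair in the same cell lies farther away.

Put $z=a_w(w'-w)$, $a=a_{w'}a_w^{-1}$ and $b=b_w^{-1}b_{w'}$. Comparing the two approximations gives
$$q^2\preceq\operatorname{dist}(z,\Gamma)\preceq q,\qquad\|a-I\|+\|b-I\|\preceq q^{1/2\nu},$$
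$$[\Psi(z+\cdot)-b\Psi\circ a]_{q^{2/3}}\preceq q^{2\kappa+1}.$$

*Step 3: rescaling.* Choose $\ell$ with $1\le\operatorname{dist}(A_p^\ell z,\Gamma)\le\|A_p\|$. Pinching, which also holds on the quotient $E_j/\Gamma$, gives $q^{-1}\preceq\rho_j^\ell\preceq q^{-2}$. Thus $\|A_p^{-\ell}\|\preceq q$ and $\|B_p^\ell\|\preceq q^{-2\kappa}$. Moreover, conjugation by $A_p^\ell$ or by $B_p^\ell$ has norm $\preceq1$.

Let $z_n$ be the component of $A_p^\ell z$ orthogonal to $\Gamma$. By (3.1), for every fixed $R$ and all large $n$,
$$\big[\Psi(z_n+\cdot)-(B_p^\ell bB_p^{-\ell})\,\Psi\circ(A_p^\ell aA_p^{-\ell})\big]_R\preceq q.$$
The two conjugated matrices tend to the identity as $n\to\infty$. So any limit point of $(z_n)$ belongs to $\Gamma$. It is also orthogonal to $\Gamma$ and has norm at least one. This contradiction shows that $\Gamma=E_j$.

*Step 4: conclusion.* All first differences of $\Psi$ are polynomials of degree at most $N$. So $\Psi$ is a polynomial of degree at most $N+1$. Its homogeneous part $P$ of degree $N+1$ satisfies $P=B_p^nP\circ A_p^{-n}\to0$, since $\kappa\le N$. Hence $\Psi\equiv0$.

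Now (3.3) gives $[\Psi_y]_{1/\Lambda_n}\lesssim\Lambda_n\theta^n$ for all $y$. Fix $R$ and apply (3.1) $O(\log\Lambda_n)$ times. We get $[\Psi_x]_R\lesssim\Lambda_n^K\theta^n\to0$. ∎

## 4. From periodic data to $C^{1+\beta}$

In this section we assume the hypotheses of Theorem A, so that $h=H_g^{-1}H_f$. We use the induction along the strong flag from [G1]. Suppose that
$$h(W^f_{\ge j})=W^g_{\ge j}.\tag{$*_j$}$$
This holds for $j=1$. By (F3), it implies $h(W_j^f)=W_j^g$. We show that $h$ is affine on these leaves in the coordinates of Lemma 2.1, and then deduce $(*_{j+1})$.

Put $A=A_j^f$ and $B=A_j^g\circ h$. These cocycles are pinched. Their return matrices at periodic points have equal eigenvalues, since different blocks have eigenvalues in disjoint annuli. By (G), either $\dim E_j=1$, or $\dim E_j=2$ and $A(p)$ has non-real eigenvalues.

### 4.1. The cocycles are conjugate

The following lemma uses Parry's homoclinic method [Pa]; compare [MP].

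**Lemma 4.1.** *There is a Hölder map $C:\mathbb T^d\to GL(E_j)$ with $C_{fx}A(x)=B(x)C_x$.*

*Proof.* Dividing both cocycles by one constant, we may assume that $A(p)$ and $B(p)$ are conjugate to orthogonal matrices. For $z$ homoclinic to $p$, put $\ell_A(z)=S^A_{zp}U^A_{pz}$. Then
$$A^{2n}(f^{-n}z)=A(p)^n\ell_A(z)A(p)^n+o(1).$$

Fix homoclinic points $z_1,\dots,z_b$ and integers $k_i\ge0$. Shadow the consecutive orbit segments $\{f^tz_i:-n\le t<n+k_i\}$ by a periodic orbit. The shadowing errors are exponentially small in $n$, and all cocycle products along these segments are bounded. Let $n\to\infty$ along a sequence for which $A(p)^n$ and $B(p)^n$ tend to $I$. The return matrices of $A$ converge to
$$A(p)^{k_b}\ell_A(z_b)\cdots A(p)^{k_1}\ell_A(z_1),$$
and likewise for $B$.

Thus corresponding words in $A(p),\ell_A(z)$ and in $B(p),\ell_B(z)$ have equal traces. Both representations of the free monoid are irreducible over $\mathbb R$, because $A(p)$ and $B(p)$ are. Irreducible real representations with equal characters are conjugate. Let $C_p$ be a conjugating matrix.

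On homoclinic points, define $C_z=U^B_{pz}C_pU^A_{zp}=S^B_{pz}C_pS^A_{zp}$. This intertwines the cocycles and both kinds of holonomy. The homoclinic points are dense and closed under local products. So $C^{\pm1}$ are bounded and Hölder on them, and extend to $\mathbb T^d$. ∎

### 4.2. The conjugacy is affine along $W_j$

Define homeomorphisms of $E_j$ by
$$\psi_x=C_x^{-1}\circ s^g_{hx}\circ h\circ(s_x|_{W_j(x)})^{-1}.$$
They fix $0$ and depend continuously on $x$. By (2.1), for $y\in W_j(x)$,
$$\psi_{fx}\circ A(x)=A(x)\psi_x,\qquad\psi_x(s_x(y)+v)=\psi_x(s_x(y))+U^A_{yx}\psi_y(U^A_{xy}v).\tag{4.1}$$

**Proposition 4.2.** *Every $\psi_x$ is linear.*

Suppose first that $\dim E_j=1$. Monotone functions are differentiable almost everywhere. Using a good leaf and (4.1), we find a transitive $x$ such that $\psi_x'(0)=c$ exists. Then $\psi_{f^nx}(v)\to cv$, so $\psi_y=c\cdot\mathrm{id}$ for all $y$.

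Now let $E_j=\mathbb R^2$. By (4.1) and pinching, the $\psi_x$ are locally Hölder with exponent $(\log\rho_j-\varepsilon)/(\log\rho_j+\varepsilon)>2/3$. We use the following known results. In the first three, $X$ is a planar map that is Hölder with exponent greater than $2/3$, and line integrals are Young integrals.

* **Degree formula** [Z, Lemmas 2.3–2.4]. If $\oint_{\partial R}X^1dX^2=c|R|$ for all squares $R$, then $\int\chi(y)\deg(X,R,y)\,dy=c\int_R\chi\circ X$ for all Lipschitz $\chi$.
* **Trees** [Z, Theorems 1.1–1.2 and Lemma 2.4]. If $\oint_\gamma X^1dX^2=0$ for all closed Lipschitz curves in a closed disk, then $X$ factors on that disk through a compact tree (a dendrite).
* **Developability** [LP, Theorem 1.3]. Suppose $X=\nabla u$ and $\operatorname{curl}\operatorname{curl}(\nabla u\otimes\nabla u)=0$ on a disk. Then each point either has a neighborhood on which $X$ is constant, or lies on a chord of the disk on which $X$ is constant.
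* **Jörgens' theorem** (see [Fi]). A convex Alexandrov solution of $\det D^2u=c>0$ on $\mathbb R^2$ is a quadratic polynomial.

**Lemma 4.3.** *Let $J_x$ be distributions on $E_j$, weakly continuous in $x$, and uniformly bounded on the $C^2$-unit ball of test functions supported in the unit disk. Suppose that, as generalized functions,*
$$J_{fx}\circ A(x)=J_x,\qquad J_y\circ U^A_{xy}=J_x(s_x(y)+\cdot)\quad(y\in W_j(x)).$$
*Then all $J_x$ are equal to one constant.*

*Proof.* Fix $x$ and a test function $\chi$. On $W_j(f^nx)$, choose a partition of unity subordinate to unit disks in the charts $s_y$, with bounded overlap and bounded $C^2$ norms. Pull it back by $f^n$. In the chart $s_x$, the disks become ellipses $D_i$ with bounded overlap and diameters tending to zero. The hypotheses give
$$|J_x(\chi)|\lesssim\sum_{D_i\cap\operatorname{supp}\chi\ne\emptyset}|D_i|\big(\sup_{D_i}|\chi|+o(1)\big).$$
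Letting $n\to\infty$ gives $|J_x(\chi)|\lesssim\|\chi\|_{L^1}$. So $J_x\in L^\infty$.

On a good leaf, use the coordinate $\pi_jH$, in which $f$ acts by similarities. Apply the Besicovitch differentiation theorem to the image of area in this coordinate. We obtain a transitive point $x$ that is a Lebesgue point of $J$, with some value $c$. In the charts $s$, the map $f^n$ is linear, so it preserves ratios of areas. Hence $J_{f^nx}\to c$ in $L^1_{\rm loc}$. Continuity finishes the proof. ∎

Apply the lemma to $\operatorname{div}\psi_x$. After subtracting a fixed multiple of the identity, which preserves (4.1), we may assume that $\operatorname{div}\psi_x=0$. Write $\psi_x=\nabla^\perp u_x$ with $u_x(0)=0$.

Now apply the lemma to the very weak Hessian determinant
$$-\tfrac12\operatorname{curl}\operatorname{curl}(\nabla u_x\otimes\nabla u_x)=-\tfrac12\sum_{a,b}\partial_a\partial_b(\psi_x^a\psi_x^b).$$
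The right side is natural under linear conjugation, and is unchanged when a constant is added to $\psi_x$. So it equals a constant $c$ independent of $x$.

For $t\in\mathbb R$ and $X=\psi_x+t\cdot\mathrm{id}$, it follows that
$$\oint_\gamma X^1dX^2=(t^2+c)\oint_\gamma v^1dv^2\tag{4.2}$$
for every closed Lipschitz curve $\gamma$. Indeed, if a subscript $\delta$ denotes mollification, then
$$\det DX_\delta=t^2+c-\tfrac12\sum\partial_a\partial_b\big(\psi^a_\delta\psi^b_\delta-(\psi^a\psi^b)_\delta\big).$$
The commutator in parentheses tends to zero in $C^1$, since the Hölder exponent exceeds $1/2$; see [CDS]. Stokes' theorem and the continuity of Young integrals give (4.2).

We distinguish three cases.

**Case $c>0$.** The first part follows the degree method of [Po, Ch. IX] and [CDS]. Work on a good leaf, and write $\psi=\nabla^\perp u$.

By the degree formula, $\deg(\psi,R,y)\ge1$ for all $y\in\psi(R)\setminus\psi(\partial R)$. Images of segments are null, so $0<|\psi(R)|\le c|R|$. In particular $\psi$ maps null sets to null sets.

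Choose $y\in\psi(R)$ outside the images of all dyadic grid lines of $R$ and of all non-transitive points. Each dyadic square that meets $\psi^{-1}(y)$ contributes at least one to $\deg(\psi,R,y)$. So this fiber is finite in $R$, and each of its points has positive index. An isolated critical point of a planar $C^1$ function has positive index only if it is a local extremum [Po, Ch. IX]. Hence there is a transitive $x$ such that $u_x$ does not change sign near $0$.

Since $u_{fx}\circ A(x)=\det A(x)\,u_x$, iteration and continuity show that no $u_z$ changes sign on $\mathbb R^2$. By (4.1), each $u_z$ lies on one side of each of its tangent planes. If both sides occurred, $u_z$ would differ from an affine function by a bounded function. All its tangent planes would then be parallel, contradicting $c>0$.

So $u_z$ or $-u_z$ is convex. The degree of its gradient is then one on the image, away from the image of the boundary. By the degree formula it is an Alexandrov solution of $\det D^2u=c$. By Jörgens' theorem, $\psi_z$ is linear.

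**Case $c=0$.** Apply developability on larger and larger disks. Every point where $\psi_x$ is not locally constant lies on a full line on which $\psi_x$ is constant. If two such lines cross, every such line meets one of them, and $\psi_x$ is constant. Otherwise $\psi_x$ is constant on all lines of one direction. Since $\operatorname{div}\psi_x=0$ and $\psi_x(0)=0$, in either case $\psi_x$ takes values in a line through $0$.

Suppose that the open invariant set $\Omega=\{x:\psi_x\ne0\}$ is nonempty, hence dense. These lines form an $A$-invariant line field on $\Omega$. It is locally Hölder, because it is locally spanned by $\psi_x(s_x(Y_x(w)))$ for a fixed $w\in E_j$.

Take a periodic point in $\Omega$. The points homoclinic to it lie in $\Omega$, and on them the line field is invariant under both holonomies. As in Lemma 4.1, the field extends to a continuous invariant line field on $\mathbb T^d$. This is impossible, since $A(p)$ has non-real eigenvalues. So $\psi_x=0$ for all $x$, and the original maps $\psi_x$ are linear.

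**Case $c<0$.** We show that this case does not occur. Rescale $\psi$ so that $c=-1$, and put
$$P_x=\tfrac12(\mathrm{id}+\psi_x),\qquad Q_x=\tfrac12(\mathrm{id}-\psi_x).$$
Work on a closed disk $D$ in a good leaf. By (4.2), there are factorizations $P=\bar P\circ\tau_1$ and $Q=\bar Q\circ\tau_2$ through compact trees $T_1,T_2$. Since $P+Q=\mathrm{id}$, the map $G(a,b)=\bar P(a)+\bar Q(b)$ is a left inverse of $(\tau_1,\tau_2)$.

*The compact set $Z=(\tau_1,\tau_2)(D)$ contains a product of two arcs.* Suppose not. Take the canonical retractions $r_i$ of $T_i$ onto finite subtrees, chosen so that $r_i$ is close to the identity, and subdivide these subtrees finely. Only countably many fibers of $r_i$ contain more than one point.

Each open $2$-cell of the product of the subtrees contains an open set disjoint from $Z$. It therefore contains a point omitted by $(r_1\tau_1,r_2\tau_2)$. Push this map away from those points into the $1$-skeleton, and compose with $G$. This approximates $\mathrm{id}_D$ by maps that factor through finite graphs, and hence by maps with nowhere dense image. That contradicts Brouwer's theorem.

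So $G$ embeds a product of arcs $I_1\times I_2$ in the plane, with some orientation $o=\pm1$. For $a<a'$ in $I_1$ and $b<b'$ in $I_2$, we claim that
$$o\cdot\det\big(\bar P(a')-\bar P(a),\ \bar Q(b')-\bar Q(b)\big)\ge0.\tag{4.3}$$
Suppose the determinant is nonzero. Extend each of the arcs $\bar P|_{[a,a']}$ and $\bar Q|_{[b,b']}$ to a path defined on $\mathbb R$ by concatenating its translates. The sum of these paths is a map $\mathbb R^2\to\mathbb R^2$ at bounded distance from a linear isomorphism. Its degree is the sign of the determinant. On each square of the grid it is an embedding with orientation $o$. Computing the degree at a point outside the image of the grid lines gives (4.3).

Call differences of two values of a map its *chords*. By (4.3), on a nonempty open set, all chords $v,v'$ of $P$ and $w,w'$ of $Q$ satisfy
$$\det(v,w)\det(v,w')\det(v',w)\det(v',w')\ge0.\tag{4.4}$$
This open set contains a transitive point. Condition (4.4) is closed and invariant under linear maps. So by (4.1) it holds for all chords of $P_p$ and $Q_p$. It says that, in $\mathbb{RP}^1$, two chord directions of $P_p$ never separate two chord directions of $Q_p$.

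Both sets of directions are nonempty, as $\operatorname{div}P_p=\operatorname{div}Q_p=1$. Both are invariant under $A(p)$, whose action on $\mathbb{RP}^1$ is conjugate to a nontrivial rotation. In particular the image of $P_p$ is not contained in a line. Being path connected, it has uncountably many chord directions. We can therefore find two disjoint orbits of the rotation, one in each set of directions. Two disjoint orbits of a nontrivial rotation interlace. This contradicts (4.4) and completes the proof of Proposition 4.2. ∎

### 4.3. The next strong foliation is preserved

Replace $C_x$ by $C_x\psi_x$, where $\psi_x$ is the original map, now known to be linear. Then
$$s^g_{hx}(hy)=C_xs_x(y)\qquad(y\in W_j(x)).\tag{4.5}$$
The new $C$ still conjugates $A$ to $B$. It is Hölder, as we see by taking $y=Y_x(w)$ in (4.5). So it intertwines the holonomies.

Assume $j<k$. For $y\in W_{\ge j}(x)$, put $\phi(x,y)=s^g_{hx}(hy)-C_xs_x(y)$. By (2.1) and (4.5),
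$$\phi(x,z)=\phi(x,y)+U^B_{yx}\phi(y,z),\qquad\phi(x,y)=0\ \text{ if }y\in W_j(x).\tag{4.6}$$

For $w\in E_{>j}$, define the Hölder function $\xi_w(x)=\phi(x,Y_x(w))$. If $x'\in W_j(x)$, then $Y_{x'}(w)\in W_j(Y_x(w))$. So (4.6) gives $\xi_w(x')=U^B_{xx'}\xi_w(x)$. By Proposition 3.3, evaluation at $p$ is injective on the linear span of the $\xi_w$. Hence for each $y$, the value $\xi_w(y)$ is a linear function of $\Phi(w):=\xi_w(p)$.

Use (4.6) with $x=p$, $y=Y_p(w)$ and $z=Y_p(w+w')=Y_y(w')$. We get linear maps $M_w$ with
$$\Phi(w+w')=\Phi(w)+M_w\Phi(w').$$
So the components of $\Phi$, together with the constants, span a finite-dimensional translation invariant space of continuous functions. Convolution with a sufficiently concentrated smooth bump is an invertible operator on this space. Therefore $\Phi$ is smooth.

Since $\Phi(0)=0$, equivariance gives
$$|\Phi(w)|=|B(p)^n\Phi(L^{-n}w)|\lesssim(\rho_je^\varepsilon/\rho_{j+1})^n\to0.$$
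Thus every $\xi_w$ vanishes, and $\phi=0$ by (4.6). So $h$ maps the fibers of $s_x$ onto the fibers of $s^g_{hx}$. This is $(*_{j+1})$.

By induction, (4.5) holds for all $j$. The same argument applies to $f^{-1}$ and $g^{-1}$. Thus $h$ is uniformly $C^{1+\beta}$ along the foliation tangent to each $E_i^f$, with an invertible derivative that is Hölder on $\mathbb T^d$.

Nearby points $x,y$ are joined by a path with one leg in each of these foliations and total length $\lesssim|x-y|$. Adding the first order expansions along the legs shows that **$h$ is a $C^{1+\beta}$ diffeomorphism**. Since $\beta$ is independent of $\varepsilon$, Theorem A now follows from Theorem B.

## 5. Proof of Theorem B

We may assume that $\alpha<\min(1,r-1)$. We prove, by descending induction on $j=k,\dots,1$, that $h$ is uniformly $C^\sigma$ along $W_{\ge j}$ for every $\sigma<r$.

Assume this for $W_{>j}$; there is nothing to assume when $j=k$. Suppose that $h$ is uniformly $C^\sigma$ along $W_{\ge j}$ for some non-integer $\sigma\in[1+\alpha,r)$.

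Fix a Hölder exponent $\beta_0\le\min(1,r-1)$ for the splittings and for the holonomies of the cocycles $A_i^f$ and $A_i^g\circ h$. Put
$$\eta=\min\{\beta_0,\tfrac12(1-\sigma/r)\},\qquad\tau=\sigma+\eta<r,\qquad\sigma'=\sigma+\eta/4,$$
where $\sigma/\infty=0$. Decrease $\eta$, by at most half, so that $\tau$ and $\sigma'$ are not integers. We will improve $\sigma$ to $\sigma'$. Use the seminorms $[\cdot]_\delta$ with $N=\lceil\tau\rceil$.

### 5.1. Changing the transversal

Near $x$ in $W_{\ge j}(x)$, use the uniformly $C^r$ coordinates $(s,t)=(s_x(y),\pi_{>j}(y-x))$. Let $T_x(s,t)\in\mathbb R^d$ be the map $h$ in these coordinates. It is jointly $C^\sigma$. It is uniformly $C^{r'}$ in $t$ for every $r'<r$, because the slices $s=\text{const}$ lie in leaves of $W_{>j}$.

It follows that
$$\partial_tT_x\in C^{\tau-1},\quad\text{uniformly in }x.\tag{5.1}$$
To see this, cut off $T_x$ and decompose it into Littlewood–Paley pieces in $t$ alone. The $n$th piece of $\partial_tT_x$ has sup norm $\lesssim2^{n(1-r')}$ and $C^\sigma$ norm $\lesssim2^n$. By interpolation, the series converges in $C^\gamma$ for $\gamma<\sigma(1-1/r')$. This includes $\gamma=\tau-1$ when $r'$ is close enough to $r$.

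Let $\gamma$ be a uniformly $C^\tau$ map from $\{|v|\le\delta\}$ to $W_{\ge j}(x)$, with $s_x(\gamma(v))=w+v$ and $|\gamma(v)-x|\lesssim\delta$. We claim that
$$[h\circ\gamma-T_x(w+\cdot,0)]_\delta\lesssim\delta^\tau.\tag{5.2}$$
In coordinates, $\gamma(v)=(w+v,\zeta(v))$ with $|\zeta|\lesssim\delta$. The difference in (5.2) equals
$$\Big(\int_0^1\partial_tT_x(w+v,\lambda\zeta(v))\,d\lambda\Big)\zeta(v).$$
By (5.1), the first factor is a polynomial with bounded coefficients plus $O(\delta^{\tau-1})$. The second is $O(\delta)$, and is such a polynomial plus $O(\delta^\tau)$. Multiplying, and discarding monomials of degree greater than $N$, gives (5.2). When $j=k$ the difference is zero.

Put $u_x(v)=T_x(v,0)-h(x)$ and $A=A_j^f$. The function $u_x(v)$ is jointly Hölder, and $[u_x]_\delta\lesssim\delta^\sigma$. Apply (5.2) first to the $f$-image of the transversal $t=0$ at $x$, and then to the transversal $t=0$ at $y$. For $y\in W_{\ge j}(x)$ with $|y-x|\lesssim\delta$, we obtain
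$$[u_{fx}\circ A(x)-Dg(hx)u_x]_\delta\lesssim\delta^\tau,\qquad[u_y\circ U^A_{xy}-u_x(s_x(y)+\cdot)]_\delta\lesssim\delta^\tau.$$
The first estimate also uses the following expansion. Let $P$ be the Taylor polynomial of $u_x$ of degree $\lfloor\sigma\rfloor$. Then
$$g(hx+u_x)=g(hx+P)+Dg(hx)(u_x-P)+O(\delta^{\sigma+\beta_0}),$$
and $g(hx+P)$ is uniformly $C^\tau$.

Fix any index $i$, stable or unstable. Put $B=A_i^g\circ h$, $\kappa=\log\rho_i/\log\rho_j$ and $u_x^i=\Pi_i^g(hx)u_x$. Since $\Pi_i^g(hy)-U^B_{xy}\Pi_i^g(hx)=O(\delta^{\beta_0})$, the two estimates give
$$[u^i_{fx}\circ A(x)-B(x)u_x^i]_\delta\lesssim\delta^\tau,\tag{5.3}$$
$$[u_y^i\circ U^A_{xy}-U^B_{xy}u_x^i(s_x(y)+\cdot)]_\delta\lesssim\delta^\tau.\tag{5.4}$$

### 5.2. Improving each component

We show that $\omega(\delta):=\sup_x[u_x^i]_\delta\lesssim\delta^{\sigma'}$.

**(a)** Suppose that $\rho_i^{-1}e^\varepsilon(\rho_je^\varepsilon)^{\sigma'}<1$. By (5.3),
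$$\omega(\delta)\le\rho_i^{-1}e^\varepsilon\omega(\rho_je^\varepsilon\delta)+C\delta^\tau.$$
Iterating until the radius reaches a fixed size gives the claim.

**(b)** Suppose that $\rho_ie^\varepsilon(\rho_je^{-\varepsilon})^{-\sigma}<1$. By (5.3),
$$\omega(\delta)\le\rho_ie^\varepsilon\omega(\rho_j^{-1}e^\varepsilon\delta)+C\delta^\tau.$$
Iterating indefinitely, and using $\omega(\delta)\lesssim\delta^\sigma$, gives $\omega(\delta)\lesssim\delta^\tau$.

For small $\varepsilon$, case (a) covers $\kappa\ge\sigma+\eta/2$ and case (b) covers $\kappa\le1$.

**(c)** It remains to treat $1<\kappa<\sigma+\eta/2$. Here $j<i\le k$. Define
$$\Psi_x^n=B^n(f^{-n}x)\,u^i_{f^{-n}x}\circ A^n(f^{-n}x)^{-1}.$$
The domains of these maps exhaust $E_j$. By (5.3), on balls where they are defined,
$$[\Psi_x^{n+1}-\Psi_x^n]_R\lesssim(\rho_ie^\varepsilon)^n(\rho_je^{-\varepsilon})^{-n\tau}R^\tau\le\rho_j^{-n\eta/4}R^\tau.$$

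For large $n$, subtract from $\Psi^n_x$ its $L^2$-projection, on the unit ball, onto the polynomials of degree at most $N$. The resulting maps converge locally uniformly to a map $\Psi_x$, and
$$[\Psi_x-u_x^i]_\delta\lesssim\delta^\tau.$$
By (I), $\Psi_x(v)$ is jointly Hölder for $|v|\le2$. Its exponent depends on $\eta$ but not on $\varepsilon$.

Identity (3.1) holds by construction. To get (3.2), apply (5.4) at $f^{-n}x$ and $f^{-n}y$, with $\delta$ a constant multiple of $(\rho_je^{-\varepsilon})^{-n}$. Then multiply by $B^n(f^{-n}y)$ and let $n\to\infty$.

Proposition 3.4 now gives $\Psi_x\equiv0$. Hence $\omega(\delta)\lesssim\delta^\tau$.

### 5.3. Conclusion

We have shown that $[u_y]_\delta\lesssim\delta^{\sigma'}$ for all $y$. Let $y$ have coordinates $(w,t)$ in the chart at $x$. Apply (5.2) at $y$ to the slice $t=\text{const}$ of that chart, reparametrized linearly using (2.1). This gives
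$$[T_x(w+\cdot,t)]_\delta\lesssim\delta^{\sigma'}.$$
By the characterization of Hölder spaces through finite differences, $T_x$ is uniformly $C^{\sigma'}$ in $s$. It is also uniformly $C^{\sigma'}$ in $t$.

Journé's theorem [J] says that a function which is uniformly $C^{\sigma'}$ along two transverse foliations with uniformly smooth leaves is $C^{\sigma'}$, for non-integer $\sigma'$. So $h$ is uniformly $C^{\sigma'}$ along $W_{\ge j}$.

Starting from $1+\alpha$, the resulting sequence of exponents increases to $r$. We must check that one $\varepsilon$ serves for all steps. Since $r$ is nonresonant, there is $\sigma_0<r$ such that no ratio $\kappa$ lies in $[\sigma_0,r]$.

Only finitely many steps have $\sigma<\sigma_0$. At all later steps, each $\kappa<\sigma_0$ falls under (b), and each $\kappa>r$ falls under (a). For these it is enough to impose the inequality in (b) at exponent $\sigma_0$, and the inequality in (a) at exponent $r$. Thus there are finitely many conditions on $\varepsilon$ in total.

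This completes the induction, so $h$ is uniformly $C^{r-}$ along $W^u$. Applying the argument to the inverses gives the same along $W^s$. By Journé's theorem, $h$ is $C^{r-}$. This proves Theorems B and A. ∎

## 6. Proof of Theorem C

We conjugate $f$ by shears carried along long orbit segments. Each shear has a large derivative in the middle of its segment, but is $C^r$-small at both ends.

Since $r<2$, we can choose $\gamma>0$ so small that
$$2-\gamma>r(1+2\gamma),\qquad1-2\gamma>r(\tfrac12+3\gamma).\tag{6.1}$$

**The map $f$.** Let $L$ have characteristic polynomial $x(x-2)(x-a)-1$, with $a$ a large integer. Its eigenvalues satisfy $0<\lambda_0<1<\lambda_1<2$, $\lambda_2>a$ and $\lambda_0\lambda_1\lambda_2=1$. Take $a$ so large that $\lambda_1\le\lambda_2^{2\gamma}$, and then $\Lambda$ so large that $\lambda_1\lambda_2\le\Lambda^\gamma$. Let $(s,t,w)$ be eigencoordinates for $(\lambda_1,\lambda_2,\lambda_0)$.

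The map $L$ has $a-2$ fixed points. Choose a fixed point $p\ne0$ and a heteroclinic orbit from $0$ to $p$. Choose a small coordinate box about $0$ that does not contain $p$ and meets this orbit only in a backward tail lying in $\{w=0\}$. Let $f=L$ outside the box. Inside it, set
$$f(s,t,w)=\big(\lambda_1s+\chi(t)\chi(w)\varphi(s),\ \lambda_2t,\ \lambda_0w\big).$$
Here $\chi$ and $\varphi$ are smooth with small supports, $0\le\chi\le1$, and $\varphi'>1-\lambda_1$. Near $0$ we require $\chi=1$ and $\varphi(s)=(\Lambda-\lambda_1)s$.

The lift of $f$ permutes the $s$-lines as $L$ does and expands each of them, so $f$ is a diffeomorphism. On the invariant $(s,t)$-planes, $Df$ is triangular with both diagonal entries uniformly greater than one. On the quotient it contracts. Hence $f$ is Anosov.

The map $f$ still has a heteroclinic orbit from $0$ to $p$, with the same forward tail. Near this orbit, the first two components of $f$ do not depend on $w$. Choose a point $z$ on it such that $f=\operatorname{diag}(\Lambda,\lambda_2,\lambda_0)$ near the closure of the backward orbit of $z$. After finitely many steps, $f=L$ near the closure of the forward orbit.

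**One shear.** Fix a nonzero smooth function $b$ supported in $(1,2)^3$. In coordinates centered at $z$, put
$$\Phi_\delta(s,t,w)=\big(s+\delta^{1-\gamma}b(s/\delta^{2\gamma},\,t/\delta,\,w/\delta^{2\gamma}),\ t,\ w\big).$$
For small $\delta$ this is a diffeomorphism, supported in a box $Q_\delta$ with sides $\delta^{2\gamma},\delta,\delta^{2\gamma}$. Its Lipschitz constant is comparable to $\delta^{-\gamma}$.

Choose $m,n$ with $\Lambda^m\asymp\delta^{-1}$ and $\lambda_2^n\asymp\delta^{-1/2}$. Then $\lambda_2^m$, $\lambda_0^{-m}$ and $\lambda_1^n$ are all $\lesssim\delta^{-\gamma}$. So $f^iQ_\delta$ stays within $O(\delta^\gamma)$ of $f^iz$ for $-m-1\le i\le n+1$.

The map $f^{-m}\Phi_\delta f^m-\mathrm{id}$ has amplitude $\lesssim\delta^{2-\gamma}$, and all three of its length scales are $\gtrsim\delta^{1+2\gamma}$. The map $f^n\Phi_\delta f^{-n}-\mathrm{id}$ has amplitude $\lesssim\delta^{1-2\gamma}$, and all three of its length scales are $\gtrsim\delta^{1/2+3\gamma}$.

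The finitely many nonlinear steps change these estimates only by constants. Indeed, they have the form $(F(s,t),\lambda_2t,\lambda_0w)$, and the $t$-side of the box is shorter than the $s$-side. So they and their inverses have bounded derivatives in the rescaled coordinates.

By interpolation between $C^1$ and $C^2$,
$$\|f^{-m}\Phi_\delta f^m-\mathrm{id}\|_{C^r}\lesssim\delta^{2-\gamma-r(1+2\gamma)},\qquad\|f^n\Phi_\delta f^{-n}-\mathrm{id}\|_{C^r}\lesssim\delta^{1-2\gamma-r(1/2+3\gamma)}.\tag{6.2}$$
Both bounds tend to zero by (6.1). The same bounds hold for the inverse maps.

**Infinitely many shears.** Take a rapidly decreasing sequence of small numbers $\delta_\ell$. The sets $f^iQ_{\delta_\ell}$, for $-m_\ell-1\le i\le n_\ell+1$, are pairwise disjoint. For equal times $i$, this holds because the boxes are disjoint. For distinct times of the same weak sign, iterate one of them to time zero and use that $z$ is isolated in its orbit closure. For times of opposite signs, use that the strict forward and backward orbits of $z$ are a positive distance apart.

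Define $h=f^i\Phi_{\delta_\ell}f^{-i}$ on $f^iQ_{\delta_\ell}$ for $-m_\ell\le i\le n_\ell$, and $h=\mathrm{id}$ elsewhere. The diameters of these sets tend to zero as $\ell\to\infty$. So $h$ is a homeomorphism close to the identity. It is not Lipschitz.

Let $g=hfh^{-1}$. It equals $f$ except on the sets $f^{-m_\ell-1}Q_{\delta_\ell}$, where it is $hf$, and on the sets $f^{n_\ell}Q_{\delta_\ell}$, where it is $fh^{-1}$. By (6.2), these modifications are summable in $C^r$, with arbitrarily small sum. So $g$ is a $C^r$ Anosov diffeomorphism, arbitrarily close to $f$.

The supports accumulate only on the orbit closure of $z$. Hence $h$ is a smooth local diffeomorphism near every periodic point other than $0$ and $p$, and the periodic data agree at those points. The points $0$ and $p$ are fixed by $h$. Each modification is trivial near them, and the modifications are summable in $C^1$. So $Dg=Df$ at these two points as well. ∎
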